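# Exponential localization in two dimensions at arbitrarily weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential dynamical localization on the whole spectrum, at arbitrarily weak disorder, for time-reversal invariant random quantum walks and for Anderson models in two dimensions. The deterministic part of the model need not be periodic, stationary or close to a localized one. For quantum walks, the phases may have any strictly positive real-analytic density. For Anderson models, the result covers Cauchy disorder of any strength added to any potential. It also covers a Baire-generic single-site density, at all couplings simultaneously.

## 1. Introduction

### 1.1 Previous results

Scaling theory [AALR] predicts that in two dimensions, for spinless particles with time-reversal symmetry, any amount of disorder localizes all states exponentially. The pure point part of this prediction is Problem 2 in [Si].

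For quantum walks in dimension two and higher, dynamical localization is known close to completely decoupled walks [HJS, J, ABJ]. Joye, Schaefer and Warzel [JSW] prove it for scattering quantum walks on any graph of bounded degree, provided all scattering matrices are close to the identity.

For Anderson models, exponential localization is known at large disorder and near spectral edges; see [FS, AM, DS, AW].

The strongest result at weak disorder is a recent preprint of OpenAI [O]. It proves pure point spectrum on $\mathbb Z^2$ for uniformly distributed potentials of any width. It explicitly asserts neither exponential decay of eigenfunctions, nor dynamical localization, nor bounds uniform in energy. To my knowledge, these properties have not been established throughout the spectrum, at all disorder strengths, for any two-dimensional Anderson model or its quantum walk analogue. We prove all three.

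### 1.2 Results

Let $V$ be a countable set of *channels*. Each $a\in V$ has a position in $\mathbb R^2$, also written $a$, and each unit square contains at most $m$ channels. The *class* $\mathcal S=\mathcal S(A,\mu,m)$ consists of all unitaries $S$ on all such spaces $\ell^2(V)$ with
$$S_{ab}=S_{ba},\qquad |S_{ab}|\le Ae^{-\mu|a-b|}.$$
The symmetry of $S$ expresses time-reversal invariance.

Let $D=\operatorname{diag}(\zeta_a)$, where the $\zeta_a$ are i.i.d. on the unit circle $\mathbb T$, with a bounded density $\tau$ relative to normalized Haar measure. Put $D_\Lambda=D1_\Lambda$. For finite $\Lambda\subset V$ and $O=V\setminus\Lambda$, define
$$S^\Lambda=S_{OO}+S_{O\Lambda}\,(D_{\Lambda\Lambda}^{-1}-S_{\Lambda\Lambda})^{-1}S_{\Lambda O}.\tag{1}$$
The inverse exists almost surely, since $\det(1-D_{\Lambda\Lambda}S_{\Lambda\Lambda})$ is a nonzero polynomial in the phases. The matrix $S^\Lambda$ describes scattering after the channels in $\Lambda$ have been *closed* by mirrors with random phases.

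Call $\tau$ *localizing for $\mathcal S$* if there are $C,c>0$ such that
$$\mathbb E|S^\Lambda_{ab}|^2\le Ce^{-c|a-b|}\quad\text{for all }S\in\mathcal S,\text{ all finite }\Lambda,\text{ and all }a,b\notin\Lambda.\tag{2}$$
Call $\tau$ *localizing* if it is localizing for every class.

Call $\tau$ *smoothed* if, for some $0\le\rho<1$ and some probability measure $\nu$ on $\mathbb T$,
$$\tau(\zeta)=\int\frac{1-\rho^2}{|\zeta-\rho\eta|^2}\,d\nu(\eta).$$
Every strictly positive real-analytic density is smoothed. Indeed, the series with Fourier coefficients $\hat\tau(k)\rho^{-|k|}$ tends uniformly to $\tau$ as $\rho\uparrow1$, so it is positive for $\rho$ near $1$. Examples are $\tau=1$ and wrapped Gaussians of arbitrarily small variance.

For $B>1$, let $\mathcal D_B$ be the complete metric space of probability densities $\tau\le B$, with the $L^1$ distance.

**Theorem 1.**

(a) Every smoothed density is localizing.

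(b) For each class $\mathcal S$, the densities localizing for $\mathcal S$ contain an open dense subset of $\mathcal D_B$. The localizing densities contain a dense $G_\delta$ subset of $\mathcal D_B$.

We say that a random unitary or self-adjoint operator $H$ is *exponentially dynamically localized* if
$$\mathbb E\sup_{\|F\|_\infty\le1}|F(H)_{ab}|\le Ce^{-c|a-b|}\qquad(a,b\in V),\tag{3}$$
where the supremum is over Borel functions. This bounds the evolution uniformly in time, with no restriction on energy. By the RAGE theorem, it implies almost surely pure point spectrum with a complete set of exponentially decaying eigenfunctions; see [AW, Ch. 7] and [JSW, §2.1].

**Theorem 2 (unitary models).** If $\tau$ is localizing and $S\in\mathcal S$, then $U=DS$ satisfies (3). The constants depend only on $\mathcal S$ and $\tau$.

**Corollary (scattering quantum walks).** Consider a graph drawn in the plane, with crossings allowed, bounded edge lengths, and boundedly many vertices per unit square. At each vertex $x$, of degree $d_x$, take any $W(x)\in U(d_x)$ and set
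$$S_\omega(x)=W(x)^{T}D_xW(x).$$
Here the $D_x$ are diagonal matrices of i.i.d. phases with a localizing density. Then the walk $U|xy\rangle=\sum_{z\sim x}S_\omega(x)_{zy}|zx\rangle$ satisfies (3).

*Proof.* Place $|xy\rangle$ at $x$. Let $\Phi|xy\rangle=|yx\rangle$ and $W=\bigoplus_x W(x)$. Then $U=\Phi W^TDW$. Conjugation by the block-diagonal unitary $DW$ turns $U$ into $DS$, where $S=W\Phi W^T$ is symmetric, unitary and of finite range. ∎

Every symmetric unitary matrix has the form $W^TW$. Thus every walk on such a graph with symmetric scattering matrices, for instance the Grover walk on $\mathbb Z^2$, is localized by arbitrarily weak Gaussian phase noise of this form.

Unlike [JSW], we use one phase per channel. One scalar phase per vertex cannot suffice in this generality: if all vertices of $\mathbb Z^2$ transmit straight ahead, the walk stays ballistic. Symmetry cannot be dropped from Theorem 2 either, as the shift operator shows.

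For Anderson models, put
$$v_a=i\,\frac{1+\zeta_a}{1-\zeta_a}\in\mathbb R .$$
If $\tau=1$, then $v_a$ is standard Cauchy. The space $\mathcal D_B$ corresponds isometrically to the densities on $\mathbb R$ bounded by $B/(\pi(1+v^2))$.

**Theorem 3 (Anderson models).** Let $T$ be real symmetric with $|T_{ab}|\le Ae^{-\mu|a-b|}$, and let $q:V\to\mathbb R$ be arbitrary. If $\tau$ is localizing, then for every $\lambda>0$ the operator
$$H=T+q+\lambda v$$
satisfies (3). The constants depend only on $A,\mu,m,\tau,\lambda$.

In particular, the conclusion holds on $\mathbb Z^2$ in the following cases.

- The Lloyd model $-\Delta+\lambda v$ with Cauchy $v$ [Ll], for every $\lambda>0$.
- Any deterministic or random potential plus arbitrarily small independent Cauchy noise, by conditioning on $q$.
- The model $-\Delta+\lambda v$ for all $\lambda>0$, for a generic single-site density in $\mathcal D_B$.

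For $\lambda\ge\lambda_0>0$ the proof uses just one class, so the conclusion then holds on an open dense set of densities. This includes compactly supported densities arbitrarily close in $L^1$ to the uniform density on $[-1,1]$. The uniform density itself is not shown to be localizing, so Theorem 3 does not contain the theorem of [O].

### 1.3 Method and credit

We regard the numbers $|S_{ab}|^2$ as electrical conductances. Averaging over one mirror phase then acts as a voltage probe, a fact known in mesoscopic physics [FSPB].

The resulting comparison of Dirichlet energies appears in [O]. So does the strategy of forcing the energy of affine functions to vanish, using a logarithmic cutoff and a sub-mean value inequality. There this is done by contradiction, for the infinite-volume limit of an i.i.d. model at fixed energy.

Here we use an explicit inequality (Lemma 3), which loses a fixed fraction of the energy of a single block. It gives a recursion for the worst block in the whole class $\mathcal S$ (Proposition 4). This uniformity removes stationarity, controls all energies at once, and leads to exponential decay. No result of [O] is assumed.

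Lemma 5 is a version of a bound in [AENSS]. Section 6 adapts the finite-volume method of [ASFH], and Section 7 adapts the second-moment arguments of [G, HJS]. The relation between random phases and Cauchy potentials goes back to [FGP]. See [Sa] for related recent work on Cauchy potentials.

Throughout, $\|\cdot\|_2$ is the Hilbert–Schmidt norm and $\|\cdot\|_1$ is the trace norm. Integrals over $\mathbb T$ use normalized Haar measure.

## 2. Closing channels

Until the last step of Section 5, the phases are Haar distributed.

For $u\in\ell^2(O)$, let $\psi$ be the unique solution of
$$\psi=u\ \text{ on }O,\qquad \psi=DS\psi\ \text{ on }\Lambda.\tag{4}$$
Then $S^\Lambda u=(S\psi)|_O$. Since $|\psi|=|S\psi|$ on $\Lambda$, the matrix $S^\Lambda$ is an isometry. It is symmetric by (1), and hence unitary. Description (4) also gives $(S^\Lambda)^{\Lambda'}=S^{\Lambda\cup\Lambda'}$ for disjoint $\Lambda,\Lambda'$.

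The entries of $S^\Lambda$ decay exponentially, with a random prefactor. The statements of Sections 2 and 3 do not involve the prefactor, so they also apply with $S^\Lambda$ in place of $S$.

Write $c(X,Z)=\sum_{a\in X,\,b\in Z}|S_{ab}|^2$. Write $c^\Lambda(X,Z)$ for the same sum for $S^\Lambda$, with closed channels omitted.

Closing one channel $x$ gives
$$S^{\{x\}}_{ab}=S_{ab}+\omega S_{ax}S_{xb},\qquad \omega=\frac{\zeta_x}{1-\zeta_xS_{xx}}.$$
Let $t_x=1-|S_{xx}|^2=c(x,V\setminus\{x\})$. If $t_x=0$, the other entries do not change. Otherwise the geometric series gives
$$\mathbb E\,\omega=0,\qquad \mathbb E|\omega|^2=1/t_x.\tag{5}$$
Thus each entry is a bounded martingale as channels are closed.

Put $Y^\Lambda_{ab}=S^\Lambda_{ab}-S_{ab}$ for $a,b\notin\Lambda$. Orthogonality of martingale increments and unitarity give
$$\mathbb E|S^\Lambda_{ab}|^2=|S_{ab}|^2+\mathbb E|Y^\Lambda_{ab}|^2,\qquad \sum_{b\notin\Lambda}\mathbb E|Y^\Lambda_{ab}|^2=c(a,\Lambda).\tag{6}$$

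**Lemma 1 (screening).** Let $X,Z$ be disjoint and let $\Lambda\subset X\cup Z$ be finite. Then
$$\mathbb E\,c^\Lambda(X,Z)\le c(X,Z),\qquad \mathbb E\sum_{a\in X\setminus\Lambda}\ \sum_{b\notin\Lambda}|S^\Lambda_{ab}-S^{\Lambda\cap X}_{ab}|^2\le c(X,Z).$$

*Proof.* By (5), closing $x\in X$ changes $c(X,Z)$ in the mean by
$$-c(x,Z)+c(X\setminus\{x\},x)\,c(x,Z)/t_x\le0.$$
The same holds for $x\in Z$, and iteration proves the first bound. By (6) applied to $S^{\Lambda\cap X}$, the second expectation equals $\mathbb E\,c^{\Lambda\cap X}(X,\Lambda\cap Z)$. Now apply the first bound. ∎

For $h,g:V\to\mathbb R^k$, with $h$ of at most linear growth and $g$ finitely supported, set
$$\mathcal E_S(h,g)=\tfrac12\sum_{a,b}|S_{ab}|^2(h_a-h_b)\cdot(g_a-g_b),\qquad \mathcal E_S(g)=\mathcal E_S(g,g).$$
Define the initial energy of $\Lambda$, its residual energy, and the loss:
$$I(\Lambda,h)=\tfrac12\sum_{a\in\Lambda\text{ or }b\in\Lambda}|S_{ab}|^2|h_a-h_b|^2,$$
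$$R(\Lambda,h)=\tfrac12\sum_{a,b\notin\Lambda}\mathbb E|Y^\Lambda_{ab}|^2|h_a-h_b|^2,$$
$$\mathcal L_S(\Lambda,h)=I(\Lambda,h)-R(\Lambda,h).$$
These sums converge, by (6) and exponential decay.

**Lemma 2 (energy comparison).**

(a) For disjoint $\Lambda,\Lambda'$, we have $\mathcal L_S(\Lambda\cup\Lambda',h)=\mathcal L_S(\Lambda,h)+\mathbb E\,\mathcal L_{S^\Lambda}(\Lambda',h)$.

(b) We have $\mathcal L_S(\Lambda,h)\ge0$. In particular, $\mathbb E\,\mathcal E_{S^\Lambda}(g)\le\mathcal E_S(g)$.

(c) If $g$ is supported in $\Lambda$, then $\mathcal L_S(\Lambda,h)\ge2\mathcal E_S(h,g)-\mathcal E_S(g)$.

*Proof.* Extend $S^\Lambda$ by zero. By (6),
$$\mathcal L_S(\Lambda,h)=\tfrac12\sum_{a,b}\big(|S_{ab}|^2-\mathbb E|S^\Lambda_{ab}|^2\big)|h_a-h_b|^2 .$$
This expression telescopes, which proves (a).

By (a), it suffices to prove (b) for $\Lambda=\{x\}$, and we may assume $t_x>0$. Let $\bar h=t_x^{-1}\sum_{a\ne x}|S_{ax}|^2h_a$. By (5) and the symmetry of $S$,
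$$R(\{x\},h)=\frac1{2t_x}\sum_{a,b\ne x}|S_{ax}|^2|S_{bx}|^2|h_a-h_b|^2=\sum_{a\neq x}|S_{ax}|^2|h_a-\bar h|^2.$$
Replacing $\bar h$ by $h_x$ can only increase the last sum, and turns it into $I(\{x\},h)$.

For (c), note that $R(\Lambda,h)$ does not depend on $h|_\Lambda$. Hence
$$R(\Lambda,h)\le I(\Lambda,h-g)=I(\Lambda,h)-2\mathcal E_S(h,g)+\mathcal E_S(g).\qquad∎$$

From now on, $f:V\to\mathbb R^2$ is the position map. We omit the argument $h$ from $I,R,\mathcal L$ when $h=f$.

## 3. The basic inequality

The next lemma concerns a set $\Gamma$ that screens a set $N$ from the exterior while being weakly coupled to both. It says that closing $\Gamma$ and $N$ loses essentially the energy carried by $N$.

**Lemma 3.** Let $V=N\sqcup\Gamma\sqcup F$, with $N,\Gamma$ finite and $|a|_\infty\le L/2$ on $N$. Put
$$g=f1_N,\qquad G=\mathcal E_S(g),\qquad \varepsilon=c(\Gamma,N\cup F),\qquad \sigma^2=\sum_{a\in F,\,b\in N}|S_{ab}|^2|a|^2 .$$
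Then
$$\mathcal L_S(N\cup\Gamma)\ \ge\ (1-\varepsilon)_+\,G-L^2\varepsilon-4\|g\|_{\ell^2}\,\sigma .$$

*Proof.* By Lemma 2(b), we may assume $\varepsilon<1$. Write $O=N\cup F$, $T=S_{OO}$, $t=S_{O\Gamma}$ and $r=S_{\Gamma\Gamma}$. The positive matrix $1-r^*r=t^*t$ has trace $\varepsilon$. Hence $d=|\det r|$ satisfies
$$1-\varepsilon\le d^2\le1,\qquad \|r^{-1}\|\le1/d .$$

Let $D$ now denote the phase matrix on $\Gamma$. For fixed $D$, define
$$T(z)=T+z\,t(1-zDr)^{-1}D\,t^T,\qquad T^\#(z)=T^*+\bar t\,(zD-r^*)^{-1}t^*,$$
$$\beta(z)=\frac{\det(zD-r^*)}{\det(1-zDr)} .$$
For all but finitely many $z\in\mathbb T$, the matrix $T(z)$ is $S^\Gamma$ with phases $zD$. At these points $T^\#(z)=T(z)^*$ and $|\beta(z)|=1$.

View the components $f_j,g_j$, $j=1,2$, as multiplication operators, and set
$$J(z)=\sum_j\operatorname{Tr}\big[g_j^2-g_jT^\#(z)f_jT(z)\big].$$
The trace runs over the finite set $N$, and the inner sums converge by exponential decay. So $J$ is a rational function. On $\mathbb T$, symmetry and unitarity of $T(z)$ give
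$$J(z)=\sum_{a,b}|T(z)_{ab}|^2\,g_b\cdot(f_b-f_a)=\mathcal E_{T(z)}(f,g).$$

The matrix $T(z)$ is holomorphic in the open unit disc. By Cramer's rule, so is $\beta(z)T^\#(z)$. Thus $\beta J$ has no pole in the open disc, and
$$d\,|J(0)|=|\beta(0)J(0)|\le\int_{\mathbb T}|J| .\tag{7}$$
If $\beta J$ has no pole on $\mathbb T$, this is the mean value inequality. Otherwise the right side is infinite.

We now estimate $J(0)$. Since $G=\sum_j\operatorname{Tr}[g_j^2-g_jT^*g_jT]$,
$$J(0)=G-\sum_j\operatorname{Tr}\big[g_j(T^\#(0)-T^*)g_jT\big]-\sum_j\operatorname{Tr}\big[g_jT^\#(0)f_j1_FT1_N\big].$$
We have $\|T^\#(0)-T^*\|_1\le\|t\|_2^2\|r^{-1}\|\le\varepsilon/d$, and therefore $\|T^\#(0)\|\le2/d$. In modulus, the first sum is at most $L^2\varepsilon/(2d)$ and the second is at most $2\|g\|_{\ell^2}\sigma/d$.

Average (7) over $D$. Since $zD$ has the same law as $D$,
$$\mathbb E\,|\mathcal E_{S^\Gamma}(f,g)|\ge dG-\tfrac12L^2\varepsilon-2\|g\|_{\ell^2}\sigma .$$

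Finally, apply Lemma 2(c) to $S^\Gamma$ and the set $N$. Use the test function $\pm d\,g$, with the sign of $\mathcal E_{S^\Gamma}(f,g)$. Together with Lemma 2(a) and (b), this gives
$$\mathcal L_S(N\cup\Gamma)\ge 2d\,\mathbb E|\mathcal E_{S^\Gamma}(f,g)|-d^2\,\mathbb E\,\mathcal E_{S^\Gamma}(g)\ge d^2G-L^2\varepsilon-4\|g\|_{\ell^2}\sigma.\qquad∎$$

## 4. The conductivity vanishes

We identify a subset of the plane with the set of channels it contains. Fix a class $\mathcal S$ and let
$$k(L)=\sup L^{-2}R(Q),$$
where the supremum is over all $S\in\mathcal S$ and all closed axis-parallel squares $Q$ of side $L$.

**Proposition 4.** $k(L)\to0$ as $L\to\infty$.

### Preliminary estimates

Put $w=\sqrt L$. Call a quantity *negligible* if it is $O(L^{-j})$ for every $j$, uniformly over $\mathcal S$. A nonnegative random variable is negligible if its mean is.

If $X$ lies within distance $O(L)$ of the origin and $\operatorname{dist}(X,Z)\ge w$, then $c(X,Z)$ is negligible. Also, for $\Lambda$ within distance $O(L)$ of the origin,
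$$\sum_{\substack{a,b\notin\Lambda\\ \max(\operatorname{dist}(a,\Lambda),\,\operatorname{dist}(b,\Lambda))\ge w}}\mathbb E|Y^\Lambda_{ab}|^2\,(1+|a|^2+|b|^2)\quad\text{is negligible.}\tag{8}$$
To see this, assume by symmetry that $a$ is the farther point from $\Lambda$. The weight is then $O((L+\operatorname{dist}(a,\Lambda))^2)$. By (6), the sum over $b$ leaves a factor $c(a,\Lambda)$, which decays exponentially in $\operatorname{dist}(a,\Lambda)$.

Now let $\Lambda_1$ be the union of a bounded number of squares $Q_i\subset\Lambda$, at mutual distances at least $4w$. We claim that
$$R(\Lambda)\le\sum_iR(Q_i)+C|\Lambda\setminus\Lambda_1|-\big[\mathcal L_S(\Lambda)-\mathcal L_S(\Lambda_1)\big]+o(1).\tag{9}$$
The bracket is nonnegative by Lemma 2.

Since $I(\Lambda)-I(\Lambda_1)\le C|\Lambda\setminus\Lambda_1|$, it suffices to show $R(\Lambda_1)\le\sum_iR(Q_i)+o(1)$. Let $X_i$ be the $w$-neighbourhood of $Q_i$. By (8), only pairs $a,b\in\bigcup_iX_i$ matter, and for them $|a-b|=O(L)$. For $a\in X_i$, the martingale property gives
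$$\mathbb E|Y^{\Lambda_1}_{ab}|^2=\mathbb E|Y^{Q_i}_{ab}|^2+\mathbb E|S^{\Lambda_1}_{ab}-S^{Q_i}_{ab}|^2 .$$
The first terms contribute at most $R(Q_i)$. The second terms have a negligible sum, by Lemma 1 with $X=X_i$ and $Z=\Lambda_1\setminus Q_i$. This proves (9).

### Proof of Proposition 4

Since $R(Q)\le I(Q)\le C|Q|$, the number $\kappa=\limsup_{L\to\infty}k(L)$ is finite. Fix a large integer $n$ and put $M=2n^2+1$. Error terms below may depend on $n$.

**Step 1: geometry.** Let $Q$ be a square of side $ML$. After a translation, it is centred at the origin. Divide it into $M^2$ cells of side $L$. In each cell take the concentric square $Q_i$ of side $L-4w$, with $Q_0$ the central one. Define
$$N=\{L/2-2w<|a|_\infty\le L/2\},\qquad \Gamma=\big\{\,\big||a|_\infty-(n+\tfrac12)L\big|\le w\big\},\qquad F=V\setminus Q.$$
Both $N$ and $\Gamma$ lie in the corridors between the $Q_i$. Therefore
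$$\Lambda_1=\bigcup_iQ_i\ \subset\ \Lambda_2=Q\setminus(N\cup\Gamma),\qquad |Q\setminus\Lambda_1|=o(L^2).$$

Let $G,\varepsilon,\sigma$ be the quantities of Lemma 3 for the random matrix $S^{\Lambda_2}$.

The variable $\sigma^2$ is negligible. For channels $a\in F$ within distance $L$ of $Q$, this follows from Lemma 1, with $X$ and $Z$ the regions inside and outside the ring $\Gamma$. For the other $a\in F$, it follows from (6) and (8).

Lemmas 2 and 3 now give
$$\mathcal L_S(Q)-\mathcal L_S(\Lambda_1)\ge\mathbb E\,\mathcal L_{S^{\Lambda_2}}(N\cup\Gamma)\ge\mathbb E[(1-\varepsilon)_+G]-L^2\,\mathbb E\varepsilon-o(1).\tag{10}$$

**Step 2: the ring is weakly coupled.** This step uses dimension two. Let $h=1$ on $\{nL\le|a|_\infty\le(n+1)L\}$. Let $h=0$ on $\{|a|_\infty\le L\}$ and on $\{|a|_\infty\ge n^2L\}$. In the two remaining regions, interpolate affinely in $\log|a|_\infty$.

Pairs with $|a-b|>w$ contribute negligibly to $\mathcal E_S(h)$. For the other pairs,
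$$|h_a-h_b|\le\frac{C|a-b|}{|a|\log n},$$
and the difference vanishes unless $L/2\le|a|_\infty\le2n^2L$. The sum of $|a|^{-2}$ over that region is at most $C\log n$. Hence, for large $L$,
$$\mathcal E_S(h)\le\varepsilon_n:=C_0/\log n,$$
where $C_0$ depends only on $\mathcal S$. We take $n$ so large that $\varepsilon_n\le1/4$.

Since $h=1$ on $\Gamma$ and $h=0$ on $N\cup F$, we have $\varepsilon=\mathcal E_{S^{\Lambda_2}}(h)$. Let $\mathcal F$ be the σ-algebra generated by the phases in $Q_0$. Lemma 2(b) gives
$$\mathbb E\varepsilon\le\varepsilon_n,\qquad \mathbb E[\varepsilon\mid\mathcal F]\le\mathcal E_{S^{Q_0}}(h)\le2\varepsilon_n+\sum_{a,b\notin Q_0}|Y^{Q_0}_{ab}|^2|h_a-h_b|^2 .\tag{11}$$
The last sum is negligible by (8).

**Step 3: the collar $N$ carries the energy of $Q_0$.** Put $N_0=N\cap\{|a|_\infty\le L/2-w\}$ and
$$G_0=\tfrac12\sum_{a,b\in N_0}|S^{Q_0}_{ab}|^2|a-b|^2 .$$
This variable is $\mathcal F$-measurable and bounded by $CL^4$. By (6) and (8),
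$$\mathbb EG_0\ge R(Q_0)-o(1).$$

In the sum defining $G$, keep only pairs in $N_0$, and use $|x|^2\ge\frac12|y|^2-|x-y|^2$. This gives
$$G\ge\tfrac12G_0-L^2\sum_{a,b\in N_0}|S^{\Lambda_2}_{ab}-S^{Q_0}_{ab}|^2 .$$
The last term is negligible by Lemma 1, with $X=Q_0\cup N_0$ and $Z=\{|a|_\infty>L/2\}$. Conditioning on $\mathcal F$ and using (11), we obtain
$$\mathbb E[(1-\varepsilon)_+G]\ge\tfrac12\mathbb E[(1-\varepsilon)G_0]-o(1)\ge\tfrac14R(Q_0)-o(1).\tag{12}$$

**Step 4: the recursion.** Combining (9)–(12),
$$R(Q)\le\sum_{i\ne0}R(Q_i)+\tfrac34R(Q_0)+\varepsilon_nL^2+o(L^2),$$
uniformly in $S$ and $Q$. Take the supremum, divide by $L^2$, and let $L\to\infty$ through the reals:
$$M^2\kappa\le(M^2-\tfrac14)\kappa+\varepsilon_n .$$
Thus $\kappa\le4C_0/\log n$ for all large $n$, and so $\kappa=0$. ∎

## 5. Decay faster than any power

**Lemma 5.** Let $T$ be a contraction on a finite-dimensional Hilbert space, $u$ a vector in that space, and $M$ a linear map from it into a Hilbert space. Then
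$$\int_{\mathbb T}\|M(1-zT)^{-1}u\|^{1/2}\le C\|M\|_2^{1/2}\|u\|^{1/2},$$
with an absolute constant $C$.

*Proof.* For a unit vector $e$, the function $\phi(z)=\langle e,(1-zT)^{-1}e\rangle$ has positive real part in the disc, and $\phi(0)=1$. Thus $|\phi|^{1/2}\le\sqrt2\operatorname{Re}\phi^{1/2}$. The mean value property and Fatou's lemma give $\int|\phi|^{1/2}\le\sqrt2$. By polarization and scaling,
$$\int_{\mathbb T}|\langle y,(1-zT)^{-1}u\rangle|^{1/2}\le C\|y\|^{1/2}\|u\|^{1/2}.$$
Take $y=M^*\gamma$, with $\gamma$ a standard complex Gaussian vector in the range of $M$, and average over $\gamma$. For $x$ in that range, $\mathbb E|\langle\gamma,x\rangle|^{1/2}$ is an absolute constant times $\|x\|^{1/2}$. Also $\mathbb E\|M^*\gamma\|^{1/2}\le\|M\|_2^{1/2}$. ∎

Write $\Sigma_r(o)=\{a:|a-o|_\infty\le r\}$.

**Proposition 6.** Let $\tau$ be smoothed and fix a class $\mathcal S$. For every $j$ there is $C_j$ such that
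$$\mathbb E|S^\Lambda_{bo}|^2\le C_jr^{-j}$$
whenever $S\in\mathcal S$, $o\in V$, $r\ge1$, $\Lambda\subset\Sigma_r(o)\setminus\{o\}$ and $b\notin\Sigma_r(o)$.

*Proof.* First let $\tau=1$, and place $o$ at the origin. Put
$$P=\Sigma_r\setminus\{o\},\qquad \Gamma=\Sigma_{2r}\setminus\Sigma_r,\qquad \Omega=\Sigma_{4r}\setminus\Sigma_{2r},\qquad F=V\setminus\Sigma_{4r}.$$

*Large annuli insulate.* The annulus $\Omega$ consists of twelve cells of side $2r$. By (9) with $L=2r$ and Proposition 4, $R(\Omega)=o(r^2)$. Points of $\Gamma$ and $F$ are at least $2r$ apart, so (6) gives
$$\mathbb E\|S^\Omega_{F\Gamma}\|_2^2\le c(F,\Gamma)+\frac{R(\Omega)}{4r^2}\longrightarrow0,\tag{13}$$
uniformly over $\mathcal S$.

*Annuli in series multiply.* Let $p(r)\le1$ be the supremum, over $S$ and $o$, of $\mathbb E\|S^P_{V\setminus\Sigma_r,\,o}\|^{1/2}$. With $S'=S^{P\cup\Omega}$, closing $\Gamma$ gives
$$S^{\Sigma_{4r}\setminus\{o\}}_{Fo}=S'_{Fo}+S'_{F\Gamma}(1-D_\Gamma S'_{\Gamma\Gamma})^{-1}D_\Gamma S'_{\Gamma o}.$$
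Replace $D_\Gamma$ by $zD_\Gamma$ and apply Lemma 5:
$$\mathbb E\|S^{\Sigma_{4r}\setminus\{o\}}_{Fo}\|^{1/2}\le\mathbb E\|S'_{Fo}\|^{1/2}+C\,\mathbb E\big[\|S'_{F\Gamma}\|_2^{1/2}\|S'_{\Gamma o}\|^{1/2}\big].$$

Apply Lemma 1 to the sets $\Sigma_r$ and $V\setminus\Sigma_{2r}$, in both orders. It shows that each of
$$\|S'_{Fo}\|,\qquad \|S'_{\Gamma o}-S^P_{\Gamma o}\|,\qquad \|S'_{F\Gamma}-S^\Omega_{F\Gamma}\|_2$$
has mean square at most $Ce^{-cr}$. All the norms involved are at most $Cr$, and $S^P$ and $S^\Omega$ are independent. With (13), we conclude that
$$p(4r)\le\delta(r)p(r)+Ce^{-cr},\qquad \delta(r)\to0 .$$

For large $r$ we have $\delta(r)\le4^{-j}/2$, so $r^jp(r)$ is bounded. By the martingale property, $\mathbb E|S^\Lambda_{bo}|^2\le\mathbb E|S^P_{bo}|^2\le p(r)$. This proves the proposition for $\tau=1$.

*Smoothed densities.* A phase with a smoothed density can be written as
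$$\zeta_a=\frac{\xi_a+\alpha_a}{1+\bar\alpha_a\xi_a},$$
with $\xi_a$ Haar distributed and $\alpha_a$ an independent random variable of modulus $\rho$. Condition on the $\alpha_a$ for $a\in\Lambda$. Let $\alpha$ be the diagonal operator with these entries on $\Lambda$ and zero elsewhere. With $M=(1-|\alpha|^2)^{1/2}$, put
$$\tilde S=-\bar\alpha+MS(1-\alpha S)^{-1}M .$$

This matrix is symmetric. It maps $\psi'=M^{-1}(\psi-\alpha S\psi)$ to $M^{-1}(S\psi-\bar\alpha\psi)$. These two vectors have equal norms, so $\tilde S$ is unitary. On $\Lambda$, the condition $\psi_a=\zeta_a(S\psi)_a$ is equivalent to $\psi'_a=\xi_a(\tilde S\psi')_a$. Off $\Lambda$, the change of variables is the identity. By (4), $S^\Lambda$ with phases $\zeta$ equals $\tilde S^\Lambda$ with phases $\xi$.

For a bounded 1-Lipschitz function $\phi$ and small $s>0$, Schur's test gives
$$\|e^{s\phi}Se^{-s\phi}-S\|\le Cs .\tag{14}$$
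Choose $s$ with $\rho(1+Cs)<1$. The Neumann series then bounds $e^{s\phi}\tilde Se^{-s\phi}$ uniformly in $\phi$. So $\tilde S$ lies in a class depending only on $\mathcal S$ and $\rho$, and the Haar case applies. ∎

## 6. Exponential decay

**Proposition 7.** Given $\mathcal S$ and $B$, there is $r_0$ with the following property. Let $\tau\in\mathcal D_B$. Suppose that, for some $r\ge r_0$,
$$\mathbb E|S^\Lambda_{ba}|^2\le r^{-40}\tag{15}$$
for all $S\in\mathcal S$, $a\in V$, $\Lambda\subset\Sigma_r(a)\setminus\{a\}$ and $b\notin\Sigma_r(a)$. Then $\tau$ is localizing for $\mathcal S$.

*Proof.* Constants depend only on $\mathcal S$ and $B$. For finite $\Lambda$, set
$$K^\Lambda=(S^*-D_\Lambda)^{-1}=S(1-D_\Lambda S)^{-1}.$$
Its compression to $V\setminus\Lambda$ is $S^\Lambda$. We need three facts.

**(i)** Averaging only over $\zeta_x,\zeta_y$ gives $\mathbb E_{\zeta_x,\zeta_y}|K^\Lambda_{xy}|^{1/2}\le C$.

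Indeed, let $P=\{x,y\}$. Then $K^\Lambda_{PP}=T(1-D_{\Lambda\cap P}T)^{-1}$, where $T=S^{\Lambda\setminus P}_{PP}$ is a contraction. Bound the densities by $B$ and apply Lemma 5.

**(ii)** For any entry $K$ of $K^\Lambda$ and any $x\in\Lambda$,
$$(\mathbb E_{\zeta_x}|K|^{1/2})^{1/2}\le C\,\mathbb E_{\zeta_x}|K|^{1/4}.$$

By the rank-one formula, $K=(\alpha_0+\alpha_1\zeta_x)/(1-\gamma\zeta_x)$, where $\gamma=S^{\Lambda\setminus\{x\}}_{xx}$ has modulus at most $1$. Put $\ell=|\alpha_0|+|\alpha_1|$ and assume $\ell>0$. The left side is at most $C\ell^{1/4}$. The expectation on the right is at least $c\,\ell^{1/4}$, because $\mathbb P(|\alpha_0+\alpha_1\zeta_x|\le\delta\ell)\le C\delta$ for all $\delta>0$.

**(iii)** For $\Lambda'\subset\Sigma=\Sigma_r(a)$ and $y\notin\Sigma$,
$$\mathbb E|K^{\Lambda'}_{ya}|^{1/4}\le\theta(y):=C\min\{r^{-5},\ r^2e^{-\mu(|y-a|_\infty-r)/4}\}.$$

If $a\notin\Lambda'$, the first bound follows from (15) and Jensen's inequality. If $a\in\Lambda'$, first average over $\zeta_a$ in
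$$K^{\Lambda'}_{ya}=S^{\Lambda'\setminus\{a\}}_{ya}\big/\big(1-\zeta_aS^{\Lambda'\setminus\{a\}}_{aa}\big).$$
The second bound follows from $K^{\Lambda'}=S+SD_{\Lambda'}K^{\Lambda'}$ and (i).

Now fix $S$ and $b$, and let
$$\varphi(a)=\sup_\Lambda\mathbb E|K^\Lambda_{ba}|^{1/4}.$$
By (i), $\varphi\le C$. Suppose $b\notin\Sigma=\Sigma_r(a)$. Split $\Lambda$ into $\Lambda'=\Lambda\cap\Sigma$ and $\Lambda''=\Lambda\setminus\Sigma$, and write $K,K',K''$ for the three corresponding matrices. Two resolvent identities give
$$K_{ba}=K'_{ba}+\sum_{y\in\Lambda''}K''_{by}\zeta_yK'_{ya}+\sum_{x\in\Lambda',\,y\in\Lambda''}K''_{bx}\zeta_xK_{xy}\zeta_yK'_{ya}.$$

The matrices $K'$ and $K''$ depend on disjoint sets of phases. In a term of the double sum, first average over $\zeta_x,\zeta_y$. Cauchy–Schwarz, (i) and (ii) give
$$\mathbb E|K''_{bx}K_{xy}K'_{ya}|^{1/4}\le C\,\mathbb E|K''_{bx}|^{1/4}\;\mathbb E|K'_{ya}|^{1/4}.$$
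Therefore
$$\varphi(a)\le\theta(b)+\sum_{y\notin\Sigma}\theta(y)\varphi(y)+C\sum_{y\notin\Sigma}\theta(y)\sum_{x\in\Sigma}\varphi(x).$$

For large $r$, we have $\sum_{y\notin\Sigma}\theta(y)e^{|y-a|_\infty/r}\le Cr^{-3}$. Also $|\Sigma|\le Cr^2$. So the finite number
$$\Phi_n=\sup_a\varphi(a)\,e^{\min(|a-b|_\infty,\,n)/r}$$
satisfies $\Phi_n\le C+Cr^{-1}\Phi_n$. For $r\ge r_0$, this bounds $\Phi_n$ uniformly in $n$. Hence $\varphi(a)\le Ce^{-|a-b|_\infty/r}$. Since $|S^\Lambda_{ba}|\le1$, (2) follows. ∎

**Proof of Theorem 1.** Part (a) follows from Propositions 6 and 7.

For (b), convolution with the Poisson kernel shows that smoothed densities are dense in $\mathcal D_B$. For each of them, Proposition 6 provides $r\ge r_0$ at which (15) holds with right side $\frac12r^{-40}$.

The variable $|S^\Lambda_{ba}|^2$ in (15) is at most $1$ and depends on at most $Cr^2$ phases. Changing the density by $\delta$ in $L^1$ therefore changes its mean by at most $Cr^2\delta$. So (15) holds on a neighbourhood of each smoothed density, which proves the first assertion.

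Every class is contained in $\mathcal S(j,1/j,j)$ for some integer $j$. Baire's theorem gives the second assertion. ∎

## 7. Dynamical localization

Let $\tau\le B$ be localizing. We use two elementary facts:
$$\int_{\mathbb T}|1-\gamma\zeta|^{-2}=\frac1{1-|\gamma|^2}\quad(|\gamma|<1),\qquad \sup_{\gamma\in\mathbb C}\int_{\mathbb T}|1-\gamma\zeta|^{-1/2}<\infty.\tag{16}$$
The supremum in (3) is the total variation of the spectral measure $\mu_{ab}$. It therefore suffices to consider continuous $F$.

### Proof of Theorem 2

Let $a\ne b$, and let $\Lambda$ be finite with $a,b\notin\Lambda$. The function $z\mapsto[S(1-zD_\Lambda S)^{-1}]_{ba}$ is rational and holomorphic in the disc. On $\mathbb T$ it equals $z^{-1}(zS)^\Lambda_{ba}$, which has modulus at most $1$. Moreover $zS\in\mathcal S$.

By Poisson's inequality and (2), its mean square is at most $Ce^{-c|a-b|}$ throughout the disc. Fix $|z|<1$ and let $\Lambda\uparrow V\setminus\{a,b\}$ in the Neumann series. For $K=S(1-zD_{V\setminus\{a,b\}}S)^{-1}$, we obtain
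$$\mathbb E|K_{ba}|^2\le Ce^{-c|a-b|}.$$

Put $\chi=(1-zD_{V\setminus\{a\}}S)^{-1}\delta_a$. This vector does not depend on $\zeta_a$, and
$$\chi_a=1,\qquad \chi_b=\frac{z\zeta_bK_{ba}}{1-z\zeta_bK_{bb}} .$$
By (16), $\mathbb E|\chi_b|^{1/2}\le Ce^{-c|a-b|}$.

With $\gamma=z(S\chi)_a$, we have
$$(1-zU)^{-1}\delta_a=\frac{\chi}{1-\gamma\zeta_a},\qquad 1-|\gamma|^2=(1-|z|^2)\|\chi\|^2 .$$
The second identity follows by taking norms in $\chi=\delta_a+zD_{V\setminus\{a\}}S\chi$. Write $G(z)=(1-zU)^{-1}$ and average over $\zeta_a$:
$$(1-|z|^2)\,\mathbb E|G(z)_{ba}|^2\le B\,\mathbb E\frac{|\chi_b|^2}{\|\chi\|^2}\le B\,\mathbb E|\chi_b|^{1/2}\le Ce^{-c|a-b|}.\tag{17}$$
This bound also holds for $a=b$.

For continuous $F$, the spectral theorem gives
$$F(U)=\lim_{s\uparrow1}\,(1-s^2)\int_{\mathbb T}F(\eta)\,G(s\bar\eta)^*G(s\bar\eta)\,d\eta .$$
By Fatou's lemma, Cauchy–Schwarz and (17), the left side of (3) is at most $C\sum_xe^{-c(|x-a|+|x-b|)/2}$. This decays exponentially in $|a-b|$. ∎

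### Proof of Theorem 3

**Step 1: reduction to (2).** Put $H_0=T+q$. For $E\in\mathbb R$, the matrix
$$S_E=1-2i\lambda(H_0-E+i\lambda)^{-1}$$
is symmetric and unitary. The estimate (14) holds for $T$ as well. For $\lambda\ge\lambda_0$, choose $s$ with $Cs\le\lambda_0/2$. Then
$$|(H_0-E+i\lambda)^{-1}_{ab}|\le2\lambda^{-1}e^{-s|a-b|}.$$
So all the $S_E$ lie in one class, independent of $E$, $q$ and $\lambda\ge\lambda_0$.

Set
$$G^\Lambda(z)=(H_0+\lambda v1_\Lambda+i\lambda1_{V\setminus\Lambda}-z)^{-1}.$$
Substitute $\psi=(H_0-E+i\lambda)\phi$ in (4). At $x\in\Lambda$, the closing condition becomes $((H_0-E)\phi)_x+\lambda v_x\phi_x=0$. Hence, for finite $\Lambda$ and distinct $a,b\notin\Lambda$,
$$(S_E^\Lambda)_{ba}=-2i\lambda\,G^\Lambda(E)_{ba}.$$

The function $G^\Lambda(z)_{ba}$ is meromorphic for $\operatorname{Im}z<\lambda$. It is bounded by $1/\lambda$ for $\operatorname{Im}z<0$. Indeed, for $\phi=G^\Lambda(z)\delta_a$, taking imaginary parts gives $\lambda\|1_{V\setminus\Lambda}\phi\|^2\le|\phi_a|$.

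Poisson's inequality and (2) now yield
$$\mathbb E|G^\Lambda(z)_{ba}|^2\le Ce^{-c|a-b|}\qquad(\operatorname{Im}z<0).\tag{18}$$
Finitely supported vectors form a common core for all these operators. By strong resolvent convergence, (18) extends to $\Lambda=V\setminus\{a,b\}$.

**Step 2: second moments.** Let $z=E-i\eta$, with $0<\eta\le1$ and $|E-q_a|\le\ell$, where $\ell\ge1$. Put
$$\chi=G^{V\setminus\{a\}}(z)\delta_a,\qquad \gamma=1-2i\lambda\chi_a .$$
Since $v_a-i=2i\zeta_a/(1-\zeta_a)$, the rank-one formula gives
$$(H-z)^{-1}\delta_a=\frac{1-\zeta_a}{1-\gamma\zeta_a}\,\chi .$$

The equation for $\chi$ implies $-\operatorname{Im}\chi_a=\lambda|\chi_a|^2+\eta\|\chi\|^2$. Equivalently, $1-|\gamma|^2=4\lambda\eta\|\chi\|^2$. The $a$-th coordinate of the same equation gives $\|\chi\|\ge c/\ell$.

For $b\neq a$, write $G^\circ=G^{V\setminus\{a,b\}}(z)$. The rank-one formula at $b$ gives
$$\chi_b=\frac{(1-\zeta_b)\,G^\circ_{ba}}{1-(1-2i\lambda G^\circ_{bb})\zeta_b}.$$
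Average over $\zeta_a$ and then $\zeta_b$ using (16), and apply (18):
$$\eta\,\mathbb E|(H-z)^{-1}_{ba}|^2\le\frac B\lambda\,\mathbb E\frac{|\chi_b|^2}{\|\chi\|^2}\le C\ell^{1/2}\,\mathbb E|\chi_b|^{1/2}\le C\ell^{1/2}e^{-c|a-b|}.\tag{19}$$
For $a=b$, the first inequality already gives the final bound.

**Step 3: integration over energy.** Let
$$\mathcal I=\{E:|E-q_a|<\ell,\ |E-q_b|<\ell\}.$$
For $F\in C_c(\mathcal I)$,
$$F(H)=\lim_{\eta\downarrow0}\frac\eta\pi\int F(E)\,\big[(H-E+i\eta)^{-1}\big]^*(H-E+i\eta)^{-1}\,dE .$$
As in the unitary case, (19) gives $\mathbb E|\mu_{ab}|(\mathcal I)\le C\ell^{3/2}e^{-c|a-b|}$.

For the remaining energies, Chebyshev's inequality gives
$$\mu_{aa}\{|E-q_a|\ge\ell\}\le\min\{1,\ \ell^{-2}(\|T\|+\lambda|v_a|)^2\}.$$
The right side has mean at most $C/\ell$, and the same holds at $b$. For every Borel set $X$, we have $|\mu_{ab}|(X)\le\sqrt{\mu_{aa}(X)\mu_{bb}(X)}$. Therefore
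$$\mathbb E|\mu_{ab}|(\mathbb R)\le C\ell^{3/2}e^{-c|a-b|}+C\ell^{-1/2}.$$
Choosing $\ell=e^{c|a-b|/2}$ proves (3). ∎
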